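\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}

\begin{document}
\title{Complete Dissipation of Finite-Energy Solutions to One-Dimensional Isentropic Gas Dynamics\footnote{MSC classes: 35L65, 35B40, 35Q31, 76N10}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the isentropic Euler equations on the line, with any adiabatic exponent $\gamma>1$ and positive density at infinity. We show that a solution with finite energy and finite total entropy production loses all of its energy as $t\to\infty$. The solution may be unbounded and contain vacuum, and no spatial decay is required beyond finite energy. As an application, the compressible Navier--Stokes equations dissipate all but an arbitrarily small part of their energy within a time that stays bounded as the viscosity vanishes. The proof rests on a global interaction estimate of Morawetz type and a rigidity property of Burgers' equation.
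\end{abstract}

\section{Introduction}

The motion of a one-dimensional isentropic gas is governed by
\[
 \left\{\begin{array}{ll}
 \partial_t\rho+\partial_x(\rho u)=0, & (t,x)\in(0,\infty)\times\R;\\
 \partial_t(\rho u)+\partial_x\big(\rho u^2+p(\rho)\big)=0. &
 \end{array}\right.\qquad (IE)
\]
We write $U=(\rho,m)$ with $m=\rho u$, and assume that $U$ approaches a constant state of positive density at infinity. After a Galilean transformation and a change of units this state is $\bar U=(1,0)$, and
\[
 p(\rho)=\frac{\theta^2}{\gamma}\rho^\gamma,\qquad \theta=\frac{\gamma-1}{2}>0,\qquad \lambda=\frac{1-\theta}{2\theta}>-\frac12 .
\]
The energy of the disturbance is
\[
 E(t)=\int_\R e(U(t,x))\,dx,\qquad e(U)=\frac12\rho u^2+\frac{\theta}{2\gamma}\big(\rho^\gamma-1-\gamma(\rho-1)\big).
\]
Let $d\nu=c_\lambda(1-s^2)^\lambda ds$ be normalized as a probability measure on $(-1,1)$. A function $\psi$ on $\R$ generates the weak entropy pair
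\begin{equation}\label{pair}
 \eta^\psi=\rho\int\psi(u+\rho^\theta s)\,d\nu(s),\qquad
 q^\psi=\rho\int(u+\theta\rho^\theta s)\,\psi(u+\rho^\theta s)\,d\nu(s).
\end{equation}
We use the kinetic formulation of Lions, Perthame and Tadmor \cite{lpt}, but impose no sign on the entropy production.

\begin{definition}\label{def}
A measurable $U=(\rho,\rho u)$ on $(0,\infty)\times\R$ is a finite-energy solution if $0\le\rho\in L^2_{loc}$, $E\in L^\infty(0,\infty)$, and there is a finite signed measure $\sigma$ on $(0,\infty)\times\R\times\R$ such that
\begin{equation}\label{kinetic}
 \partial_t\eta^\psi(U)+\partial_xq^\psi(U)=-\int_{\xi\in\R}\psi''(\xi)\,d\sigma(t,x,\xi)
\end{equation}
in distributions whenever $\psi''\in C_c^\infty(\R)$. We put $\Lambda=\|E\|_{L^\infty}+\|\sigma\|$.
\end{definition}

The choices $\psi=1$ and $\psi=\xi$ give (IE). This class contains the bounded entropy solutions of \cite{diperna83,dcl,lpt,lps} when their initial energy is finite. For these $\sigma\ge0$, and the energy inequality gives $\|\sigma\|\le E(0)$. It also contains the inviscid limits of Navier--Stokes flows constructed by Chen and Perepelitsa \cite{cp} when both end states equal $\bar U$, as we check in Section \ref{completion}.

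Smooth solutions conserve $E$, and one-dimensional sound waves do not disperse. Any decay of $E$ must therefore come from shocks. It is natural to expect that shocks eventually remove everything.

\begin{conjecture}\label{conj}
The energy of every finite-energy solution to (IE) tends to zero as $t\to\infty$.
\end{conjecture}

To our knowledge this has been open even for bounded entropy solutions. Earlier decay results are of two kinds; see Table \ref{known}.

\paragraph{Small data} Glimm and Lax \cite{gl} proved decay for the solutions of genuinely nonlinear $2\times2$ systems that they constructed from data of small oscillation. For small compactly supported disturbances, DiPerna \cite{diperna75} and Liu \cite{liu} showed that solutions of the Glimm scheme approach N-waves. These arguments follow individual waves and need a bound on the total variation.

\paragraph{Large data} Results without smallness rely on entropies instead.
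\begin{itemize}
\item Chen and Frid proved that bounded periodic entropy solutions converge to their mean \cite{cf1}. For localized disturbances they obtained convergence in the self-similar variable $x/t$ \cite{cf2}. This does not decide whether $E(t)\to0$, since a disturbance of finite energy is invisible at that scale.
\item Dispersive estimates for a gas surrounded by vacuum are given in \cite{lpt,tsuge}.
\item The closest work is that of Talamini \cite{talamini}, who proved a dispersive space-time estimate for bounded vanishing viscosity solutions of strictly hyperbolic, genuinely nonlinear $2\times2$ systems. Ancona, Marconi and Talamini \cite{amt} proved a Liouville theorem for bounded solutions of such systems without entropy production. Strict hyperbolicity excludes vacuum.
\end{itemize}

\begin{table}[h]
\caption{Hypotheses in earlier results on decay to a constant state}\label{known}
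\begin{center}\small
\begin{tabular}{|c|c|c|c|}\hline
Glimm--Lax \cite{gl} & DiPerna \cite{diperna75}, Liu \cite{liu} & Chen--Frid \cite{cf1,cf2} & Talamini \cite{talamini}\\ \hline
small oscillation & small, compact & bounded; periodic & bounded, strictly\\
 & support & or at scale $x/t$ & hyperbolic\\ \hline
\end{tabular}
\end{center}
\end{table}

\paragraph{Main Results} We prove Conjecture \ref{conj} for all $\gamma>1$.

\begin{theorem}\label{main}
Every finite-energy solution to (IE) satisfies
\[
 E(t)=\sigma\big((t,\infty)\times\R\times\R\big)\quad\hbox{for a.e. } t>0 .
\]
In particular, after a modification on a null set of times, $E(t)\to0$ as $t\to\infty$. Moreover, for all $T>0$,
\begin{equation}\label{spacetime}
 \int_0^\infty\!\!\int_\R\min(e,1)^3\,dxdt\lesssim\Lambda^2,\qquad
 \int_0^T\!\!\int_\R\min(e,1)^2\,dxdt\lesssim\Lambda^2+\Lambda^{5/3}T^{1/3},
\end{equation}
with constants depending only on $\gamma$.
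\end{theorem}

Our second result concerns the Navier--Stokes equations
\[
 \partial_t\rho+\partial_x(\rho u)=0,\qquad
 \partial_t(\rho u)+\partial_x\big(\rho u^2+p(\rho)\big)=\eps\,\partial_x^2u.\qquad (NS)
\]
Data with $(\rho_0-1,u_0)\in H^\infty(\R)$ and $\inf\rho_0>0$ give a global smooth solution of positive density \cite{kanel}.

\begin{theorem}\label{viscous}
Let $U_0^\eps=(\rho_0^\eps,\rho_0^\eps u_0^\eps)$, $0<\eps\le1$, be such data, and let $E^\eps(t)$ be the energy of the solution to (NS). Assume that $U_0^\eps\to U_0$ a.e. and $E^\eps(0)\to\int e(U_0)\,dx<\infty$ as $\eps\to0$, and that
\begin{equation}\label{data}
 \sup_\eps\int_\R\Big(\eps^2\frac{|\partial_x\rho_0^\eps|^2}{(\rho_0^\eps)^3}+\rho_0^\eps|u_0^\eps|\Big)dx<\infty .
\end{equation}
Then for every $\tau>0$ there are $T,\eps_0>0$ such that $E^\eps(t)\le\tau$ whenever $t\ge T$ and $\eps\le\eps_0$.
\end{theorem}

\begin{remark}
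No decay rate for $E$ can depend on $\Lambda$ alone. A smooth simple wave of amplitude $\delta$ and length $\delta^{-2}$ has energy of order one, and keeps it for a time of order $\delta^{-3}$. The same example shows that the power $T^{1/3}$ in \eqref{spacetime} is sharp.
\end{remark}

\begin{remark}
Taking $\sigma=0$, we see that $\bar U$ is the only finite-energy solution without entropy production. The bound on $\int\rho_0^\eps|u_0^\eps|$ in \eqref{data} is used only to quote the compactness theorem of \cite{cp}.
\end{remark}

\paragraph{Notations} The following conventions hold throughout.
\begin{itemize}
\item Constants in $\lesssim$ and $O(\cdot)$ depend on $\gamma$ and on the auxiliary functions chosen, never on the solution. The total variation of a measure $\mu$ is $\|\mu\|$.
\item We fix an even $\varphi\in C_c^\infty(-2,2)$ which equals $1$ on $[-1,1]$ and is nonincreasing in $|x|$. A time cutoff is a function $\vartheta\in C_c^\infty(0,\infty)$ with $0\le\vartheta\le1$ and $\int|\vartheta'|\le2$.
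\item For $P=(P^0,P^1)$ and $Q=(Q^0,Q^1)$ we write $[P,Q]=P^0Q^1-P^1Q^0$ and $\operatorname{div}P=\partial_tP^0+\partial_xP^1$.
\item In proving Theorem \ref{main} we assume $\Lambda=1$. If $\Lambda>0$, this is achieved by passing to $U(\Lambda t,\Lambda x)$.
\end{itemize}

\section{Motivation}

We describe the plan informally. In the frame $y=x-\theta t$, a weak right-moving wave $\alpha$ nearly satisfies
\begin{equation}\label{burgers}
 \partial_t\alpha+\partial_y(\kappa\alpha^2)=0,\qquad
 \partial_t(\alpha^2)+\partial_y\Big(\frac{4\kappa}{3}\alpha^3\Big)=0,\qquad \kappa=\frac{1+\theta}{4}.
\end{equation}
The second law becomes accurate at late times because $\sigma$ is finite. The scaling that preserves both \eqref{burgers} and the energy is $t\sim T$, $y\sim T^{2/3}$, $\alpha\sim T^{-1/3}$. The system \eqref{burgers} has no nonzero global solution of finite energy, and from this we shall deduce
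\begin{equation}\label{goal}
 \int_0^T\!\!\int_\R|\alpha|^3\,dydt=o(T^{2/3}).
\end{equation}
This estimate is used twice. It bounds the energy flux, so the energy cannot leave the window $|y|\lesssim T^{2/3}$. By H\"older's inequality it also shows that this window holds almost no energy. Hence no energy is left.

To make this rigorous we must control the set where $U$ is far from $\bar U$, as well as the interaction of the two families of waves. Only weak entropies are available, so we cannot use an arbitrary entropy that vanishes near $\bar U$. We use oscillating generators $\psi$ instead. They detect every state other than $\bar U$ and the vacuum, and they are negligible near $\bar U$.

\section{Review of Weak Entropies and the Interaction Identity}

Let $w=u+\rho^\theta$ and $z=u-\rho^\theta$ be the Riemann invariants. Formula \eqref{pair} can be written as
\begin{equation}\label{kernel}
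 \eta^\psi=\int\psi\chi\,d\xi,\quad q^\psi=\int\big(\theta\xi+(1-\theta)u\big)\psi\chi\,d\xi,\quad
 \chi=c_\lambda(w-\xi)_+^\lambda(\xi-z)_+^\lambda .
\end{equation}
If $\psi$ is convex, then $\eta^\psi$ is convex in $(\rho,m)$, see \cite{lpt}. Near $\bar U$ we use the coordinates $a=w-1$, $b=z+1$, and put $r=|a|+|b|$. There $e$ is comparable to $r^2$. The characteristic speeds are
\[
 c_+=\theta+2\kappa a+\tfrac{1-\theta}{2}b,\qquad c_-=-\theta+\tfrac{1-\theta}{2}a+2\kappa b .
\]

By a \emph{pair} we shall mean $P=(\eta,q)=(\eta^\psi,q^\psi)+\hbox{const}$, with $\psi\in C_c^\infty(\R)$. A pair is smooth near $\bar U$, and
\begin{equation}\label{entropyeq}
 q_a=c_+\eta_a,\qquad q_b=c_-\eta_b,\qquad \theta(2+a-b)\eta_{ab}=\tfrac{1-\theta}{2}(\eta_b-\eta_a).
\end{equation}

If $\psi$ is supported in $[-K,K]$, then \eqref{pair} vanishes unless $|u|\le K+\rho^\theta$. For $\rho\ge1$ the relevant set of $s$ has $\nu$-measure $O(\rho^{-\theta\min(1,1+\lambda)})$. Thus, with constants depending only on $\gamma$, $K$ and $\sup|\psi|$,
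\begin{equation}\label{size}
 |\eta^\psi|+|q^\psi|\lesssim\rho\ \ \hbox{if }\rho\le1,\qquad
 |\eta^\psi|+|q^\psi|\lesssim G:=1+\rho+\rho^{\gamma/2}\ \ \hbox{always}.
\end{equation}
Note that $G(U)\in L^2_{loc}$, and that $G\lesssim e$ outside any neighbourhood of $\bar U$.

\paragraph{Prescribing a pair near $\bar U$} The next lemma replaces the usual Goursat problem for entropies.

\begin{lemma}\label{jets}
(i) The fourteen numbers $\eta^\psi$, $q^\psi$, $\partial_a^j\eta^\psi$, $\partial_b^j\eta^\psi$ $(1\le j\le6)$, evaluated at $\bar U$, can be prescribed arbitrarily by choosing $\psi\in C_c^\infty(\R)$.

(ii) If a pair has all of these numbers zero, then it is $O(r^7)$. If they are all zero except $\partial_a^k\eta(\bar U)=k!$, for some $1\le k\le 6$, then
\begin{equation}\label{expansion}
 \eta=a^k(1+O(r))+O(r^7),\qquad q-c_+\eta=-\frac{2\kappa}{k+1}a^{k+1}(1+O(r))+O(r^7).
\end{equation}
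\end{lemma}

\begin{proof}
(i) Put $A=(1-\xi)_+^\lambda$ and $B=(1+\xi)_+^\lambda$. Up to nonzero factors, the fourteen functionals of $\psi$ are the distributions $AB$, $\xi AB$, $A^{(j)}B$, $AB^{(j)}$. We show that they are linearly independent.

Near $\xi=1$ a vanishing linear combination gives $\sum_{j\ge1}c_jA^{(j)}=hA$ with $h$ smooth. The distribution $A^{(j)}$ is nonzero and homogeneous of degree $\lambda-j$ in $1-\xi$. Testing with $\psi((1-\xi)/\tau)$ and letting $\tau\to0$ shows that $c_6=0$, then $c_5=0$, and so on. The same argument applies at $\xi=-1$. Finally $AB$ and $\xi AB$ are independent.

(ii) In the first case set $k=7$. Let $\eta_j(b)=\partial_a^j\eta(0,b)$, so that $\eta_0=O(|b|^7)$. Differentiating the last equation of \eqref{entropyeq} in $a$ gives
\[
 \theta(2-b)\eta_j'+\tfrac{1-\theta}{2}\eta_j=\big(\tfrac{1-\theta}{2}-(j-1)\theta\big)\eta_{j-1}',\qquad j\ge1 .
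\]
For $j<k$ we have $\eta_j(0)=0$, hence $\eta_j=O(|b|^7)$ by induction. Taylor's formula in $a$ now gives the claims for $\eta$. Next, $q_b=c_-\eta_b$ yields $q(0,b)=O(|b|^7)$. Integrating $\partial_a(q-c_+\eta)=-2\kappa\eta$ gives the claims for $q$.
\end{proof}

For $k=1,2,3$ we fix a pair $P_k^+=(\eta_k^+,q_k^+)$ satisfying \eqref{expansion}. Its reflection
\[
 P_k^-(\rho,m)=\big(\eta_k^+(\rho,-m),\,-q_k^+(\rho,-m)\big)
\]
is again a pair, and its density is $\eta_k^-=(-b)^k(1+O(r))+O(r^7)$.

\paragraph{The interaction identity} We use the quantitative form of the div-curl lemma attributed to Varadhan; see Tartar \cite{tartar} and Golse--Perthame \cite{gp}. Here $\|\cdot\|_*$ denotes the norm of $L^\infty_tL^1_x$.

\begin{lemma}\label{interaction}
Let $P,Q\in L^2_{loc}$ be vector fields on $(0,\infty)\times\R$, with $\|Q\|_*<\infty$ and $\operatorname{div}Q=\mu$ a finite measure. Suppose that $\Phi\in L^\infty$ satisfies $\Phi_x=P^0$ and $|\Phi_t+P^1|\le n(dt)\otimes dx$ for a finite measure $n$. Then for every time cutoff $\vartheta$,
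\[
 \Big|\iint\vartheta(t)\varphi\Big(\frac xR\Big)[P,Q]\,dxdt\Big|\le
 \|\Phi\|_{L^\infty}\Big(2\|Q^0\|_*+\|\mu\|+\frac{C_\vartheta}{R}\|Q^1\|_*\Big)+\|n\|\,\|Q^0\|_* .
\]
\end{lemma}

\begin{proof}
Mollify $P$, $Q$ and $\Phi$ in $(t,x)$. This does not increase the norms on the right. The mollified functions satisfy
\[
 [P,Q]=\operatorname{div}(\Phi Q)-\Phi\operatorname{div}Q-(\Phi_t+P^1)Q^0 .
\]
Multiply by $\vartheta(t)\varphi(x/R)$ and integrate by parts. The left side passes to the limit because $P,Q\in L^2_{loc}$.
\end{proof}

Call a pair \emph{quadratic} if it is $O(r^2)$ at $\bar U$. Then $|P|_2:=\sup|\psi''|+\sup(|P|/e)$ is finite. For quadratic $P$ and $Q$ we apply the lemma with $\Phi=\int_{-\infty}^xP^0(U)$. Since $P^1(U)\in L_t^\infty L_x^1$, we may take for $n$ the time marginal of $|\operatorname{div}P(U)|$. As $\Lambda=1$, we obtain
\begin{equation}\label{bilinear}
 \Big|\iint\vartheta(t)\varphi\Big(\frac xR\Big)[P,Q](U)\,dxdt\Big|\le\Big(4+\frac{C_\vartheta}{R}\Big)|P|_2|Q|_2 .
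\end{equation}

Let $\cD$ be the real span of the functions $\int_I[P_k,Q_k]\,dk$. Here $I$ is a compact interval, and $P_k,Q_k$ are real quadratic pairs whose generators depend continuously on $k$ in $C_c^\infty$. Constant families are allowed. By \eqref{size}, \eqref{bilinear} and Fubini's theorem, each $D\in\cD$ has a constant $C_D$ such that, for all time cutoffs,
\begin{equation}\label{classD}
 |D|\le C_DG^2,\qquad \limsup_{R\to\infty}\Big|\iint\vartheta(t)\varphi\Big(\frac xR\Big)D(U)\,dxdt\Big|\le C_D .
\end{equation}

\section{A Global Space-time Estimate}

\begin{proposition}\label{morawetz}
There is a neighbourhood $\cN=\{r<\delta\}$ of $\bar U$, depending only on $\gamma$, such that
\[
 \int_0^\infty\!\!\int_\R\omega(U)^2\,dxdt\lesssim1,\qquad\hbox{where}\quad
 \omega=\left\{\begin{array}{ll}|ab|+r^3&\hbox{in }\cN,\\ G&\hbox{outside }\cN.\end{array}\right.
\]
\end{proposition}

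Since $\min(e,1)^3\lesssim\omega^2$, this contains the first estimate of \eqref{spacetime}. We prove it by dividing the set of states into regions.

\paragraph{States near the vacuum or near $\bar U$} By \eqref{expansion},
\[
 D_0:=[P_2^-,P_2^+]+[P_2^+,P_3^+]+[P_3^-,P_2^-]=2\theta a^2b^2(1+O(r))+\frac\kappa6(a^6+b^6)+O(r^7).
\]
Lemma \ref{jets} provides two generators for which $(\eta^\psi,q^\psi)$ equals $(1,0)+O(r^7)$ and $(0,1)+O(r^7)$ respectively. Subtract these constants, and let $D_1$ be the bracket of the two resulting pairs. Then $D_1=O(r^{14})$ near $\bar U$.

By \eqref{size}, $D_1=1+O(\rho)$ for $\rho\le1$, uniformly in $u$. Fix $\rho_0\in(0,\frac12)$ so that $D_1\ge\frac12$ for $\rho\le\rho_0$. Since $D_0$ is bounded there, we can choose first $A$ large and then $\delta$ small so that $D_2=D_0+AD_1\in\cD$ satisfies
\begin{equation}\label{D2}
 D_2\ge1\quad\hbox{if }\rho\le\rho_0,\qquad D_2\gtrsim a^2b^2+r^6\quad\hbox{in }\cN .
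\end{equation}
We also require that $\cN\subset\{\frac12<\rho<2,\ |u|<1\}$.

\paragraph{Dense or fast states} For $K\ge4$ let $\beta_K(\xi)=(1-\varphi(\xi/2))\varphi(\xi/K)$. The pairs $P,Q$ generated by $\beta_K$ and $\xi\beta_K$ vanish near $\bar U$ and are $O(1+\rho u^2+\rho^\gamma)$ uniformly in $K$. The second derivatives of their generators are uniformly bounded too. Hence $|P|_2+|Q|_2\lesssim1$. Symmetrizing in $s$ and $s'$, we find
\[
 [P,Q]=\frac\theta2\rho^{\gamma+1}\iint(s-s')^2\beta_K(u+\rho^\theta s)\,\beta_K(u+\rho^\theta s')\,d\nu(s)d\nu(s')\ge0 .
\]
The interval $\{s:|u+\rho^\theta s|\le4\}$ has length $8\rho^{-\theta}$, and it misses $(-1,1)$ if $|u|>4+\rho^\theta$. Thus for a sufficiently large $\rho_1>2$, the limit of the double integral as $K\to\infty$ has a positive lower bound on
\[
 \cF=\{\rho>\rho_1\}\cup\{\rho>\rho_0,\ |u|>4+\rho_1^\theta\}.
\]
On this set $G^2\lesssim\rho^{\gamma+1}$. So \eqref{bilinear} and Fatou's lemma give
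\begin{equation}\label{far}
 \iint_{\{U\in\cF\}}G^2\,dxdt\lesssim1 .
\end{equation}

\paragraph{Intermediate states} There remains the compact set
\[
 \cK=\{\rho_0\le\rho\le\rho_1,\ |u|\le4+\rho_1^\theta\}\setminus\cN .
\]
We detect its states through the singularities of $\chi$ at $\xi=w$ and $\xi=z$. These singularities also drive the reduction of Young measures in \cite{lps}.

\begin{lemma}\label{oscillating}
For every $\tau>0$ there is $D\in\cD$ such that $D\ge1$ on $\cK$ and $D\ge-\tau\min(e,1)^3$ on $\{\rho\le\rho_1\}$.
\end{lemma}

\begin{proof}
A state in $\cK$ has $z<w$ and differs from $\bar U$. So at least one of $w,z$ lies outside $\{-1,1\}$. By compactness there is a real $\beta\in C_c^\infty(\R\setminus\{-1,1\})$ such that $\beta(w)\ne0$ or $\beta(z)\ne0$ for every state in $\cK$.

For $k\ge0$ let $(\eta_k,q_k)$ be the complex pair generated by $\beta(\xi)e^{ik\xi}$. By \eqref{kernel}, $q_k=(1-\theta)u\eta_k-i\theta\partial_k\eta_k$. Therefore
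\begin{equation}\label{exact}
 \operatorname{Im}(\bar\eta_kq_k)=-\frac\theta2\,\partial_k|\eta_k|^2 .
\end{equation}

On a small closed neighbourhood $\cN'$ of $\bar U$, the function $\beta\chi$ is smooth in $(U,\xi)$. There $\eta_k$, $q_k$ and all their $U$-derivatives decay faster than any power of $k$. Let $B_1,\dots,B_{14}$ be pairs dual to the functionals of Lemma \ref{jets}. There are rapidly decreasing coefficients $c_j(k)$ such that all fourteen numbers vanish for
\[
 Z_k=(\eta_k,q_k)-\sum_jc_j(k)B_j .
\]
By Lemma \ref{jets}(ii), Taylor's formula and \eqref{size}, for every $l$ we have
\begin{align}
 |Z_k|&\le C_l(1+k)^{-l}r^7&&\hbox{in }\cN',\label{Z1}\\
 \big|[\operatorname{Re}Z_k,\operatorname{Im}Z_k]-\operatorname{Im}(\bar\eta_kq_k)\big|&\le C_l(1+k)^{-l}&&\hbox{if }\rho\le\rho_1.\label{Z2}
\end{align}

Let $n=2\lceil\lambda\rceil+3$. For $1\le N\le M$ put
\[
 D_{N,M}=\frac2\theta\int_0^M\min(k,N)^n\,[\operatorname{Re}Z_k,\operatorname{Im}Z_k]\,dk\in\cD .
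\]
By \eqref{Z1}, $|D_{N,M}|\lesssim r^{14}$ in $\cN'$. By \eqref{exact}, \eqref{Z2} and an integration by parts,
\[
 D_{N,M}=n\int_0^Nk^{n-1}|\eta_k|^2\,dk-N^n|\eta_M|^2+O(1)\qquad\hbox{if }\rho\le\rho_1 .
\]
In both statements the constants do not depend on $N$ or $M$.

The functions $\beta\chi(U,\cdot)$ with $\rho\le\rho_1$ form a precompact subset of $L^1(\R)$. Indeed, they vanish for large $|u|$, have norm $O(\rho)$, and depend continuously on $(\rho,u)$ for $\rho>0$. Hence $\eta_M\to0$ uniformly on $\{\rho\le\rho_1\}$, and we can choose $M=M(N)$ with $N^n|\eta_M|^2\le1$ there. With $C_*$ independent of $N$, we obtain on $\{\rho\le\rho_1\}$
\[
 D_{N,M}\ge-C_*\min(e,1)^3,\qquad D_{N,M}\ge\int_0^Nk^{n-1}|\eta_k|^2\,dk-C_* .
\]

For $U\in\cK$ the real function $\beta\chi(U,\cdot)$ is not of class $C^{\lceil\lambda\rceil}$, so it is not in $H^{\lceil\lambda\rceil+1}$. Since $\eta_k$ is its Fourier transform, the last integral increases to $+\infty$ as $N\to\infty$. The integral is continuous in $U$, so the divergence is uniform on $\cK$. Choose $N$ with $D_{N,M}\ge C_*/\tau$ on $\cK$, and take $D=\tau D_{N,M}/C_*$.
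\end{proof}

\begin{proof}[Proof of Proposition \ref{morawetz}]
Let $D_3=D_2+(1+\max_{\cK}|D_2|)D$, with $D$ from Lemma \ref{oscillating}. If $\tau$ is small enough, then \eqref{D2} shows that $D_3\gtrsim\omega^2$ on $\{\rho\le\rho_0\}\cup\cN\cup\cK$. All other states lie in $\cF$. Hence
\[
 \omega^2\le CD_3+C'G^2\mathbf 1_{\cF}
\]
for all states. The result follows from \eqref{classD}, \eqref{far} and Fatou's lemma.
\end{proof}

\section{An Energy Flux Estimate}

We now work in the coordinates $(t,y)$, $y=x-\theta t$, and prove \eqref{goal}. Let $\alpha=a$ where $U\in\cN$ and $\alpha=0$ elsewhere. Put
\[
 v=\eta_1^+,\qquad f=q_1^+-\theta\eta_1^+,\qquad \zeta=\eta_2^+,\qquad g=q_2^+-\theta\eta_2^+ ,
\]
all evaluated at $U$. By \eqref{kinetic},
\begin{equation}\label{laws}
 v_t+f_y=\mu_1,\qquad \zeta_t+g_y=\mu_2,\qquad \|\mu_1\|+\|\mu_2\|\lesssim1 .
\end{equation}
Using \eqref{expansion} in $\cN$ and \eqref{size} outside $\cN$, we find
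\begin{equation}\label{model}
\begin{aligned}
 v&=\alpha+O(\alpha^2+\omega),& f&=\kappa\alpha^2+O(\omega),\\
 \zeta&=\alpha^2+O(\omega),& g&=\tfrac{4\kappa}3\alpha^3+O(|\alpha|\omega+\omega^2),
\end{aligned}
\end{equation}
together with
\begin{equation}\label{crude}
 |\alpha|\le\delta,\qquad |g|\lesssim\omega,\qquad \alpha^2+|v-\alpha|+|f|+|\zeta|+|g|\lesssim e .
\end{equation}

Write $\Delta_hF(t,y)=F(t,y+h)-F(t,y)$. Let $\cA_\ell$ be convolution in $y$ with $\varphi(y/\ell)$, normalized to have integral one. The next lemma applies the interaction identity to increments, as Golse and Perthame \cite{gp} do for scalar laws.

\begin{lemma}\label{quartic}
For $T\ge1$ and $h\in\R$,
\[
 \int_0^T\!\!\int_\R\alpha^4\,dydt\lesssim T^{1/3},\qquad
 \int_0^T\!\!\int_\R|\Delta_h\alpha|^4\,dydt\lesssim|h|^{1/2}+T^{1/6}.
\]
\end{lemma}

\begin{proof}
Let $P=\Delta_h(v,f)$ and $Q=\Delta_h(\zeta,g)$. We have the identity
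\[
 \Delta_h\alpha\cdot\tfrac{4\kappa}3\Delta_h(\alpha^3)-\kappa\big(\Delta_h(\alpha^2)\big)^2=\tfrac\kappa3|\Delta_h\alpha|^4 .
\]
Let $\hat\alpha$ and $\hat\omega$ denote the sums of the values of $|\alpha|$ and $\omega$ at $y$ and $y+h$. Split $\Delta_hv\,\Delta_hg=\Delta_h\alpha\,\Delta_hg+\Delta_h(v-\alpha)\,\Delta_hg$, and use $|g|\lesssim\omega$ in the second term. Then \eqref{model} and \eqref{crude} give
\[
 [P,Q]=\tfrac\kappa3|\Delta_h\alpha|^4+O(\hat\alpha^2\hat\omega+\hat\omega^2).
\]

We apply Lemma \ref{interaction} with $\Phi=\int_y^{y+h}v$, taking for $n$ the time marginal of $|\mu_1|$. By \eqref{crude}, $|\Phi|\lesssim|h|^{1/2}+1$. The quantity $J=\int_0^T\!\int\alpha^4$ is finite, again by \eqref{crude}. Let $R\to\infty$ and then $\vartheta\uparrow\mathbf 1_{(0,T)}$. Proposition \ref{morawetz} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{increment}
 \int_0^T\!\!\int|\Delta_h\alpha|^4\lesssim1+|h|^{1/2}+J^{1/2}.
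\end{equation}

Since $|\cA_\ell\alpha|\lesssim\ell^{-1/2}$, we have $\int_0^T\!\int|\cA_\ell\alpha|^4\lesssim T/\ell$. Estimating $\alpha-\cA_\ell\alpha$ by \eqref{increment}, we get
\[
 J\lesssim T/\ell+1+\ell^{1/2}+J^{1/2}.
\]
The choice $\ell=T^{2/3}$ gives $J\lesssim T^{1/3}$. The second claim now follows from \eqref{increment}.
\end{proof}

The reflected solution $(\rho,-m)(t,-x)$ gives the same bound for $b$. The set $\{U\notin\cN\}$ has measure $O(1)$ by Proposition \ref{morawetz}. This proves the second estimate of \eqref{spacetime}.

\paragraph{Rigidity of the limit system} We use the following theorem of De Lellis, Otto and Westdickenberg \cite{dow}; the bounded case goes back to Panov \cite{panov}. Suppose that $V\in L^4_{loc}$ satisfies, in an open set,
\[
 V_t+(V^2/2)_y=0,\qquad (V^2/2)_t+(V^3/3)_y\le0 .
\]
Then a potential $H$ with $H_y=V$ and $H_t=-V^2/2$ is a viscosity solution of $H_t+H_y^2/2=0$.

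\begin{lemma}\label{rigidity}
If $\bar\alpha\in L^4_{loc}\cap L_t^\infty L_y^2$ solves both equations \eqref{burgers} on $(0,\infty)\times\R$, then $\bar\alpha=0$.
\end{lemma}

\begin{proof}
The theorem just quoted applies to $V=2\kappa\bar\alpha$. Its potential $H$ is uniformly continuous, since $H_y\in L_t^\infty L_y^2$ and $H_t\in L_t^\infty L_y^1$. Uniformly continuous viscosity solutions are determined by their initial values \cite{ishii}. So $H$ is given by the Hopf--Lax formula, which implies $V_y\le1/t$.

The second equation of \eqref{burgers} is an equality. Hence the same reasoning applies to $V(S-t,-y)$ on $(0,S)\times\R$, and it gives $V_y\ge-1/(S-t)$. Letting $S\to\infty$, we see that $V(t,\cdot)$ is nondecreasing. As it lies in $L^2(\R)$, it vanishes.
\end{proof}

\begin{lemma}\label{vanishing}
For each rational $h>0$,
\[
 T^{1/3}\,\|\cA_{hT^{2/3}}\alpha\|_{L^\infty((T,2T)\times\R)}\to0\qquad\hbox{as }T\to\infty .
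\]
\end{lemma}

\begin{proof}
Take any $T_n=\ell_n^3\to\infty$ and any $y_n\in\R$. Define
\[
 (\alpha_n,v_n,f_n,\zeta_n,g_n,\omega_n)(t,y)=(\ell_n\alpha,\ \ell_nv,\ \ell_n^2f,\ \ell_n^2\zeta,\ \ell_n^3g,\ \ell_n^2\omega)(\ell_n^3t,\ y_n+\ell_n^2y).
\]
It suffices to show that $\cA_h\alpha_n\to0$ in $L^\infty_{loc}((0,\infty)\times\R)$ along a subsequence.

By \eqref{crude}, Proposition \ref{morawetz} and Lemma \ref{quartic}, for each fixed $S\ge1$ we have
\begin{gather}
 \|\alpha_n\|_{L^\infty_tL^2_y}+\|f_n\|_*\lesssim1,\qquad \|v_n-\alpha_n\|_*+\|\omega_n\|_{L^2}^2\lesssim\ell_n^{-1},\label{resc1}\\
 \int_0^S\!\!\int|\alpha_n-\cA_h\alpha_n|^4\lesssim h^{1/2}+\ell_n^{-1/2}S^{1/6}.\label{resc2}
\end{gather}
The measure $\partial_tv_n+\partial_yf_n$ has total variation $O(\ell_n^{-1})$. On $\{t>t_0\}$, with $t_0>0$, the measure $\partial_t\zeta_n+\partial_yg_n$ has total variation $|\mu_2|(\{t>\ell_n^3t_0\})$, which tends to zero.

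For fixed $h$, the functions $\cA_h\alpha_n$ are uniformly bounded and uniformly Lipschitz in $y$. The equation for $v_n$ and \eqref{resc1} give, for a.e. $t$ and $t'$,
\[
 \sup_y|\cA_h\alpha_n(t,y)-\cA_h\alpha_n(t',y)|\lesssim h^{-2}|t-t'|+h^{-1}\ell_n^{-1}.
\]
By the Arzel\`a--Ascoli argument and a diagonal extraction, $\cA_h\alpha_n$ converges in $L^\infty_{loc}$ for every rational $h>0$. By \eqref{resc2}, $\alpha_n$ then converges in $L^4_{loc}$ to some $\bar\alpha\in L^\infty_tL^2_y$.

By \eqref{model}, both $f_n-\kappa\alpha_n^2$ and $\zeta_n-\alpha_n^2$ are $O(\omega_n)$, while
\[
 g_n-\tfrac{4\kappa}3\alpha_n^3=O(|\alpha_n|\omega_n+\ell_n^{-1}\omega_n^2).
\]
These errors and $v_n-\alpha_n$ tend to zero in $L^1_{loc}$. So $\bar\alpha$ solves \eqref{burgers}, and $\bar\alpha=0$ by Lemma \ref{rigidity}. The limit of $\cA_h\alpha_n$ is therefore $\cA_h\bar\alpha=0$.
\end{proof}

\begin{proposition}\label{flux}
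As $T\to\infty$, we have $\displaystyle\int_0^T\!\!\int_\R\big(|\alpha|^3+|g|\big)\,dydt=o(T^{2/3})$.
\end{proposition}

\begin{proof}
Fix a rational $h>0$ and let $\ell=hT^{2/3}$. On $(T,2T)\times\R$, Lemma \ref{vanishing} and the energy bound give
\[
 \iint|\cA_\ell\alpha|^3\lesssim T\,\|\cA_\ell\alpha\|_{L^\infty}=o(T^{2/3}).
\]
On the same strip, interpolation between $L^2$ and $L^4$ and Lemma \ref{quartic} give
\[
 \iint|\alpha-\cA_\ell\alpha|^3\lesssim T^{1/2}\big(\ell^{1/2}+T^{1/6}\big)^{1/2}\lesssim h^{1/4}T^{2/3}+T^{7/12}.
\]
Since $h$ is arbitrary, $\int_T^{2T}\!\int|\alpha|^3=o(T^{2/3})$. Summing over dyadic intervals proves \eqref{goal}. By \eqref{model} and Proposition \ref{morawetz}, the remaining part of $g$ contributes at most a multiple of $\int_0^T\!\int(|\alpha|\omega+\omega^2)\lesssim T^{1/2}$.
\end{proof}

\section{Completion of the Proof}\label{completion}

\paragraph{The energy of each family} We claim that
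\begin{equation}\label{families}
 \frac1T\int_T^{2T}\!\!\int_\R\eta_2^\pm(U)\,dxdt\to0
\end{equation}
as $T\to\infty$ through the integers. By reflection it is enough to treat $\zeta=\eta_2^+(U)$. Let $\varphi_T(y)=\varphi(y/T^{2/3})$.

The support of $\varphi_T$ in the strip $T<t<2T$ has area $O(T^{5/3})$. So \eqref{model}, H\"older's inequality and Propositions \ref{morawetz} and \ref{flux} give
\[
 \frac1T\int_T^{2T}\!\!\int\varphi_T|\zeta|\lesssim T^{-4/9}\Big(\int_T^{2T}\!\!\int|\alpha|^3\Big)^{2/3}+T^{-1/6}\to0 .
\]
For the part outside this window we use \eqref{laws}. For a.e. $t_0$ and a.e. $t\in(T,2T)$ with $T>t_0$,
\[
 \Big|\int(1-\varphi_T)\zeta(t)\,dy\Big|\le\int(1-\varphi_T)|\zeta(t_0)|\,dy+\frac{C}{T^{2/3}}\int_0^{2T}\!\!\int|g|+|\mu_2|\big([t_0,\infty)\times\R\big).
\]
The first two terms tend to zero as $T\to\infty$, the second by Proposition \ref{flux}. The third tends to zero as $t_0\to\infty$. This proves \eqref{families}.

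\paragraph{Proof of Theorem \ref{main}} Write $\langle\xi\rangle=(1+\xi^2)^{1/2}$. For integers $K\ge1$ define $\psi_K$ by
\[
 \psi_K''(\xi)=\varphi\big(K^{-1}\log\langle\xi\rangle\big),\qquad \psi_K(0)=\psi_K'(0)=0 .
\]
Let $e_K$ be $\eta^{\psi_K}$ minus its first order Taylor polynomial in $(\rho,m)$ at $\bar U$. Let $F_K$ be the associated flux, normalized by $F_K(\bar U)=0$. The same construction applied to $\xi^2/2$ produces $e$. Since $\psi_K$ and $\xi^2/2-\psi_K$ are convex,
\[
 0\le e_K\le e,\qquad e_K\to e\quad\hbox{pointwise}.
\]
The function $\psi_K$ grows linearly, and $F_K=O(r^2)$ near $\bar U$ by \eqref{entropyeq}. Therefore
\begin{gather*}
 |F_K|\le C_Ke,\\
 e_K\le C_K\big(1+\rho|u|+\rho^{1+\theta}\big)\le C_K'\big(1+e^{\frac{\gamma+1}{2\gamma}}\big).
\end{gather*}
We may thus integrate \eqref{kinetic} in $x$. For some constant $L_K$ and a.e. $t$,
\begin{equation}\label{balance}
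 \int_\R e_K(U(t))\,dx=L_K+\int_{(t,\infty)\times\R\times\R}\psi_K''\,d\sigma .
\end{equation}

We show that $L_K=0$. The gradient of $e_K$ vanishes at $\bar U$, hence so does $\partial_a\partial_be_K$, by \eqref{entropyeq}. So there are constants $k_\pm$ for which $R_K=e_K-k_+\eta_2^+-k_-\eta_2^-$ is $O(r^3)$. Together with the growth bounds, this gives for every $\tau>0$
\[
 |R_K|\le C_K\min\big(e^{3/2},e^{\frac{\gamma+1}{2\gamma}}\big)\le\tau e+C_{K,\tau}\min(e,1)^3 .
\]
Average \eqref{balance} over $(T,2T)$ and let $T\to\infty$. By \eqref{families} and the first estimate of \eqref{spacetime}, $|L_K|\le\tau$. Hence $L_K=0$. Letting $K\to\infty$ in \eqref{balance}, dominated convergence gives $E(t)=\sigma((t,\infty)\times\R\times\R)$. \qed

\paragraph{Proof of Theorem \ref{viscous}} We quote the compactness theorem of Chen and Perepelitsa \cite{cp}. Under our hypotheses and for any $\gamma>1$, the functions $(\rho^\eps)^{\gamma+1}$ and $\rho^\eps|u^\eps|^3$ stay bounded in $L^1_{loc}([0,\infty)\times\R)$ as $\eps\to0$. Moreover, every sequence $\eps\to0$ has a subsequence along which $U^\eps=(\rho^\eps,m^\eps)$ converges a.e. to some $U$.

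Suppose that the theorem fails. Since $E^\eps$ is nonincreasing, there are $\tau>0$ and such a subsequence for which
\begin{equation}\label{absurd}
 \liminf_{\eps\to0}E^\eps(T)\ge\tau\qquad\hbox{for every }T .
\end{equation}

We first check that $U$ satisfies Definition \ref{def}. We drop the superscript $\eps$ from $\rho$ and $u$. The energy identity reads $\frac{d}{dt}E^\eps=-\eps\int u_x^2$. Following Kanel' \cite{kanel}, put $\tilde u=u+\eps\rho_x/\rho^2$. Then $\rho(\tilde u_t+u\tilde u_x)=-p_x$, and so
\[
 \frac{d}{dt}\int e(\rho,\rho\tilde u)\,dx=-\eps\int|(\rho^\theta)_x|^2\,dx .
\]
By \eqref{data}, these two identities imply
\begin{equation}\label{dissipation}
 \eps\int_0^\infty\!\!\int_\R\big(u_x^2+|(\rho^\theta)_x|^2\big)\,dxdt\le C ,
\end{equation}
where from now on $C$ may depend on the family of data.

If $\psi''\in C_c^\infty$, then $\partial_m\eta^\psi=\int\psi'(u+\rho^\theta s)\,d\nu$ is bounded, and
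\begin{equation}\label{nsentropy}
 \partial_t\eta^\psi+\partial_x\big(q^\psi-\eps u_x\partial_m\eta^\psi\big)=-\eps u_x\int\psi''(u+\rho^\theta s)\big(u_x+s(\rho^\theta)_x\big)\,d\nu(s).
\end{equation}
The right side has the form $-\int\psi''(\xi)\,d\sigma^\eps$, with $\|\sigma^\eps\|\le C$ by \eqref{dissipation}. The viscous flux tends to zero in $L^2$.

The bounds quoted from \cite{cp} make $\eta^\psi(U^\eps)$ and $q^\psi(U^\eps)$ locally equi-integrable. They converge a.e. where the limit density is positive. Where it vanishes they tend to zero in $L^1_{loc}$, because $\rho u^2=\rho^{1/3}(\rho|u|^3)^{2/3}$. Hence $U$ satisfies \eqref{kinetic}, with $\sigma$ a weak limit of $\sigma^\eps$. The other conditions of Definition \ref{def} follow from Fatou's lemma.

It remains to compare $E^\eps$ with the energy $E$ of $U$. This is where the slow variation of $\psi_K''$ is used. Put $m_*=\langle u\rangle+\rho^\theta$. The ratio $\langle u+\rho^\theta s\rangle/m_*$ is at most $1$. It is at least $\frac13$ if $\rho^\theta\le\langle u\rangle/2$, and at least $\frac13|s+u\rho^{-\theta}|$ otherwise. The density of $\nu$ lies in $L^2$, so the logarithm of this ratio is bounded in $L^1(\nu)$, uniformly in $(\rho,u)$. Since $\int s\,d\nu=0$,
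\[
 \Big|\int s\,\psi_K''(u+\rho^\theta s)\,d\nu\Big|\le\int\big|\psi_K''(u+\rho^\theta s)-\varphi(K^{-1}\log m_*)\big|\,d\nu\lesssim\frac1K .
\]

The pair $(e_K,F_K)$ satisfies \eqref{nsentropy} with $\psi''=\psi_K''$. Test this equation with $\varphi(x/R)$ times the function of $t$ that equals $1$ on $[0,T]$ and decreases linearly to $0$ on $[T,T+1]$. We use $0\le\psi_K''\le1$, the last estimate and \eqref{dissipation}. The result is
\begin{align*}
 \int\varphi\Big(\frac xR\Big)e_K(U_0^\eps)\,dx&-\int_T^{T+1}\!\!\int\varphi\Big(\frac xR\Big)e_K(U^\eps)\,dxdt\\
 &\le E^\eps(0)-E^\eps(T+1)+\frac CK+C_{K,T}\Big(\frac1R+\sqrt{\frac\eps R}\Big).
\end{align*}
Let $\eps\to0$, then $R\to\infty$, then $K\to\infty$. By Fatou's lemma, $e_K\le e$ and \eqref{absurd}, we obtain
\[
 \int e(U_0)\,dx-\int_T^{T+1}E(t)\,dt\le\int e(U_0)\,dx-\tau .
\]
Thus $\int_T^{T+1}E\ge\tau$ for every $T$, which contradicts Theorem \ref{main}. \qed

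\begin{thebibliography}{99}
\bibitem{amt} F. Ancona, E. Marconi and L. Talamini. ``Liouville type theorem and kinetic formulation for $2\times2$ systems of conservation laws.'' arXiv:2502.12840.
\bibitem{cf1} G.-Q. Chen and H. Frid. ``Decay of entropy solutions of nonlinear conservation laws.'' \textit{Archive for Rational Mechanics and Analysis} 146(1999): 95--127.
\bibitem{cf2} G.-Q. Chen and H. Frid. ``Large-time behavior of entropy solutions of conservation laws.'' \textit{Journal of Differential Equations} 152(1999): 308--357.
\bibitem{cp} G.-Q. Chen and M. Perepelitsa. ``Vanishing viscosity limit of the Navier--Stokes equations to the Euler equations for compressible fluid flow.'' \textit{Communications on Pure and Applied Mathematics} 63(2010): 1469--1504.
\bibitem{dow} C. De Lellis, F. Otto and M. Westdickenberg. ``Minimal entropy conditions for Burgers equation.'' \textit{Quarterly of Applied Mathematics} 62(2004): 687--700.
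\bibitem{dcl} X. Ding, G.-Q. Chen and P. Luo. ``Convergence of the Lax--Friedrichs scheme for isentropic gas dynamics I, II.'' \textit{Acta Mathematica Scientia} 5(1985): 415--432, 433--472.
\bibitem{diperna75} R. J. DiPerna. ``Decay and asymptotic behavior of solutions to nonlinear hyperbolic systems of conservation laws.'' \textit{Indiana University Mathematics Journal} 24(1975): 1047--1071.
\bibitem{diperna83} R. J. DiPerna. ``Convergence of the viscosity method for isentropic gas dynamics.'' \textit{Communications in Mathematical Physics} 91(1983): 1--30.
\bibitem{gl} J. Glimm and P. D. Lax. ``Decay of solutions of systems of nonlinear hyperbolic conservation laws.'' \textit{Memoirs of the American Mathematical Society} 101(1970).
\bibitem{gp} F. Golse and B. Perthame. ``Optimal regularizing effect for scalar conservation laws.'' \textit{Revista Matem\'atica Iberoamericana} 29(2013): 1477--1504.
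\bibitem{ishii} H. Ishii. ``Uniqueness of unbounded viscosity solution of Hamilton--Jacobi equations.'' \textit{Indiana University Mathematics Journal} 33(1984): 721--748.
\bibitem{kanel} Ya. I. Kanel'. ``On a model system of equations of one-dimensional gas motion.'' \textit{Differential Equations} 4(1968): 374--380.
\bibitem{lps} P.-L. Lions, B. Perthame and P. E. Souganidis. ``Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates.'' \textit{Communications on Pure and Applied Mathematics} 49(1996): 599--638.
\bibitem{lpt} P.-L. Lions, B. Perthame and E. Tadmor. ``Kinetic formulation of the isentropic gas dynamics and $p$-systems.'' \textit{Communications in Mathematical Physics} 163(1994): 415--431.
\bibitem{liu} T.-P. Liu. ``Decay to N-waves of solutions of general systems of nonlinear hyperbolic conservation laws.'' \textit{Communications on Pure and Applied Mathematics} 30(1977): 585--610.
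\bibitem{panov} E. Yu. Panov. ``Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy.'' \textit{Mathematical Notes} 55(1994): 517--525.
\bibitem{talamini} L. Talamini. ``Strong time regularity and decay of $L^\infty$ solutions to $2\times2$ systems of conservation laws.'' arXiv:2507.18427.
\bibitem{tartar} L. Tartar. \textit{From Hyperbolic Systems to Kinetic Theory: A Personalized Quest.} Berlin: Springer, 2008.
\bibitem{tsuge} N. Tsuge. ``Large time decay of solutions to isentropic gas dynamics.'' \textit{Quarterly of Applied Mathematics} 65(2007): 135--143.
\end{thebibliography}
\end{document}
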